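\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\renewcommand{\labelenumi}{(\roman{enumi})}

\def\Q{\mathbb Q}
\def\LL{\mathcal L}
\def\PP{\mathcal P}
\def\II{\mathcal I}
\def\MM{\mathcal M}
\def\OO{\mathcal O}
\def\g{\mathfrak g}
\def\f{\mathfrak f}
\def\ol{\overline}
\def\wh{\widehat}
\DeclareMathOperator{\Cor}{Cor}
\DeclareMathOperator{\Li}{Li}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\coLie}{coLie}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Vect}{Vect}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator*{\colim}{colim}

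\begin{document}

\title{Mixed Tate motives over $p$-adic fields and the $K(\pi,1)$ conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the $K(\pi,1)$ conjecture of Beilinson and Bloch--Kriz, up to any given weight, for all $p$-adic fields with sufficiently large residue field, in particular for all but finitely many of the fields $\Q_p$. For pseudo algebraically closed fields of characteristic zero we prove it in all weights. If the field contains enough roots of unity, we also obtain Goncharov's universality and freeness conjectures. The Beilinson--Soul\'e conjecture is not assumed. The roots of unity are removed by lifting polylogarithms from a finite extension to a line punctured only at rational points.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Motives and cohomology are taken with rational coefficients. All fields, except residue fields, have characteristic zero.

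The motivic complexes of a field $F$ form a commutative differential graded algebra
$$N(F)=\bigoplus_{m\geq 0}R\Gamma(F,\Q(m)),\qquad H^i(N(F)_m)=K_{2m-i}^{(m)}(F).$$
S.~Bloch and I.~Kriz \cite{BK} defined mixed Tate motives over $F$ as graded comodules over the Hopf algebra $H^0$ of the bar construction of $N(F)$. Denote by $\LL(F)$ the Lie coalgebra of its indecomposables. The bar construction is expected to have no other cohomology. In negative degrees this is the Beilinson--Soul\'e vanishing conjecture. In positive degrees it is the \emph{$K(\pi,1)$ conjecture}, which goes back to A.~Beilinson \cite[5.10]{Bei}. L.~Positselski \cite[Appendix C]{Pos} showed that it makes sense independently of the vanishing conjecture: it says that every morphism of degree $\geq 2$ between iterated extensions of Tate motives is a composition of morphisms of degree one.

A.~Goncharov made two further predictions. By the \emph{universality conjecture} \cite[Conjecture 17]{GICM}, $\LL(F)$ is spanned by multiple polylogarithms with arguments in $F$. By the \emph{freeness conjecture} \cite{G95}, the Lie coalgebra $\LL(F)/\LL_1(F)$ is cofree.

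For a number field the $K(\pi,1)$ conjecture follows from Borel's computation of $K$-theory, and universality was recently proved by Kupers, Rudenko and Sierra \cite{KRS2}. For a general field, polylogarithmic descriptions of motivic cohomology have been established in the two top degrees \cite{Bol2} and in weights at most three \cite{KRS1}. A $p$-adic field has infinite transcendence degree, and its rational $K$-theory is unknown. In this paper we treat such fields in arbitrary weight.

\subsection{Definitions}

By an \emph{algebra} we mean a commutative dg algebra over $\Q$ with an additional weight grading $A=\bigoplus_{m\geq0}A_m$, where $A_0=\Q$. It has a minimal model $(\Sym V,d)$, constructed by induction on the weight. The space $V$ is the cohomology of the complex $Q(A)$ of derived indecomposables. Set
$$L^j(A)=H^{j+1}Q(A),\qquad \LL(A)=L^0(A).$$
The quadratic part of $d$ gives a cobracket $\delta\colon\LL(A)\to\Lambda^2\LL(A)$. The cohomology of the bar construction of $A$ is the free graded commutative algebra on $L^*(A)$. We write $L^j(F)$ and $\LL(F)$ when $A=N(F)$.

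\begin{definition}
An algebra $A$, or a field, is \emph{$K(\pi,1)$ up to weight $n$} if $L^j_m=0$ for $j>0$ and $m\leq n$. A positively graded Lie coalgebra $\mathcal C$ is \emph{cofree up to weight $n$} if $H^i(\Lambda^\bullet\mathcal C)_m=0$ for $i\geq2$ and $m\leq n$.
\end{definition}

Denote by $\PP(F)\subset\LL(F)$ the subcoalgebra spanned by the multiple polylogarithms with arguments in $F$. They are defined in Section \ref{sec:cor}.

A field is \emph{pseudo algebraically closed} (PAC) if every geometrically integral variety over it has a rational point. Such fields are infinite, and their finite extensions are PAC. Pseudofinite fields and infinite algebraic extensions of finite fields are examples \cite[Chapter 11]{FJ}.

\begin{definition}
A field $F$ is \emph{admissible with residue field $\kappa$} in the following two cases:
\begin{enumerate}
\item $F$ is henselian for a discrete valuation whose residue field $\kappa$ is finite or PAC;
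\item $F=\kappa$ is PAC.
\end{enumerate}
Given $n$, let $\ell_1,\ell_2$ be the two smallest primes invertible in $\kappa$. Set $M_s=\ell_s^{\,n^2}$ and $M=M_1M_2$.
\end{definition}

\subsection{Main results}

\begin{theorem}\label{th:main}
For every $n$ there is a number $q(n)$ such that every admissible field with $|\kappa|\geq q(n)$ is $K(\pi,1)$ up to weight $n$.
\end{theorem}

\begin{theorem}\label{th:roots}
Let $F$ be admissible with $|\kappa|\geq q(n)$, and assume that $F$ contains the $M$-th roots of unity. Then $\LL_m(F)=\PP_m(F)$ for $m\leq n$, and $\LL(F)/\LL_1(F)$ is cofree up to weight $n$.
\end{theorem}

\subsubsection{Local and pseudo algebraically closed fields}

\begin{corollary}\label{cor:local}
\begin{enumerate}
\item For $p\geq q(n)$, the field $\Q_p$ and all its finite extensions are $K(\pi,1)$ up to weight $n$. If moreover $p\equiv1 \bmod 6^{n^2}$, they satisfy the universality and freeness conjectures up to weight $n$.
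\item The $K(\pi,1)$ conjecture holds in all weights for every PAC field, and for every algebraic extension of $\Q_p$ with infinite residue field.
\end{enumerate}
\end{corollary}

\subsubsection{Algebraic $K$-theory}

\begin{corollary}\label{cor:K}
Let $F$ be as in Theorem \ref{th:main}. If the Beilinson--Soul\'e conjecture holds for $F$ in weights $\leq n$, then $H^i(\Lambda^\bullet\LL(F))_m\cong K^{(m)}_{2m-i}(F)$ for all $i$ and all $m\leq n$.
\end{corollary}

\begin{remark}
\begin{enumerate}
\item The number $q(n)$ comes from the Lang--Weil estimates and grows with $n$. So we do not prove the conjecture in all weights for a fixed field $\Q_p$.
\item Theorem \ref{th:main} requires neither roots of unity nor radicals in $F$. We do not know whether Theorem \ref{th:roots} holds without roots of unity.
\end{enumerate}
\end{remark}

\subsection{The outline of the paper}

Let $\ol N(F)$ be the algebra obtained from $N(F)$ by killing the generators of weight one. In Section \ref{sec:rank} we show, for any field, that a cohomology class of $\ol N(F)$ of positive degree is polylogarithmic modulo decomposables. Here we use the rank filtration of J.~Rognes \cite{Rog} and the vanishing theorem of \cite{GKRW2}. This reduces all three conjectures to the cofreeness of $\PP(F)/\PP_1(F)$.

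In Sections \ref{sec:powers} and \ref{sec:free} we prove this cofreeness when $\mu_M\subset F$. We use the generating series of multiple polylogarithms from \cite{Rud2}, and we separate its terms by distribution relations, as was done for quadratically closed fields in \cite{CGRR}. This works only when the arguments are high powers. By playing the two primes $\ell_1,\ell_2$ against each other, we show that such polylogarithms span $\PP(F)$.

It remains to descend from $F'=F(\mu_M)$ to $F$. Bass and Tate \cite{BT} studied a simple extension of $F$ by lifting its symbols to $F(t)$, and such lifts were constructed for polylogarithmic complexes in \cite{Rud1,Bol1}. In Section \ref{sec:lift} we construct lifts all of whose singularities are rational. It follows that $\LL(F')/\LL(F)$ is cofree up to weight $n$, which turns out to be enough for the descent. The proofs are completed in Section \ref{sec:proofs}.

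\subsection{Conventions}

Algebras and complexes are considered up to quasi-isomorphism. Tensor products, quotients, colimits and mapping spaces of them are derived. A \emph{ring} is a filtered colimit of connected smooth $\Q$-algebras, and we use the notation $N$, $L^j$, $\LL$ for rings and varieties as well. Duals of vector spaces carry their linearly compact topology. For them, subspaces are closed, and tensor products and free Lie algebras are completed in each degree.

\section{Preliminary results}

\subsection{Algebras and Lie coalgebras}

A morphism of algebras $A\to B$ gives an exact sequence
\begin{equation}\label{eq:les}
\dots\to L^j(A)\to L^j(B)\to L^j(B\otimes_A\Q)\to L^{j+1}(A)\to\dots
\end{equation}
We use the Shirshov--Witt theorem in the following form: a graded quotient of a positively graded cofree Lie coalgebra is cofree. Dually, a graded subalgebra of a free Lie algebra is free on any minimal graded space of generators.

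\begin{lemma}\label{lem:degree}
If $A$ is $K(\pi,1)$ up to weight $n$ and $\LL(A)$ is cofree up to weight $n$, then $H^i(A_m)=0$ for $i\geq2$ and $m\leq n$.
\end{lemma}

\begin{proof}
In weights $\leq n$ the minimal model is $\Lambda^\bullet\LL(A)\otimes\Sym V'$, with $V'$ in degrees $\leq0$. For a monomial, let $a$ be the number of its factors from $V'$ and $b$ their total weight. The differential of an element of $V'$ is decomposable of degree $\leq1$, so each of its monomials has a factor from $V'$. Hence every term of $d-\delta\otimes1$ either increases $a$, or preserves $a$ and decreases $b$. This gives a finite filtration in each weight whose associated graded complex has differential $\delta\otimes1$. The cohomology of that complex lies in degrees $\leq1$.
\end{proof}

\subsection{Correlators}\label{sec:cor}

Let $R$ be a ring and $S\subset R$ a finite set with invertible differences. We call $C=\mathbb A^1_R\setminus S$ a \emph{split line}. By localization, $N(C)$ is a free $N(R)$-module on $1$ and the classes of the units $t-a$, $a\in S$. So $N(C)\otimes_{N(R)}\Q=\Q\oplus\Q^S[-1]$, with $\Q^S$ in weight one. For this algebra
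\begin{equation}\label{eq:fibre}
L^0=\coLie(\Q^S),\qquad L^j=0\quad(j\neq0),
\end{equation}
where $\coLie$ denotes the cofree Lie coalgebra.

For a number field $E$, the coalgebra $\LL(E)$ is that of the Tannakian category of mixed Tate motives. For a split line over $E$, the Lie algebra dual to \eqref{eq:fibre}, with the outer action of $\LL(E)^\vee$, is that of the motivic fundamental group of Deligne and Goncharov. Both facts are in \cite{Lev}. This action is by special derivations. Its coefficients are Goncharov's \emph{correlators} $\Cor(x_0,\dots,x_m)\in\LL_m(E)$, where $x_i\in S$; see \cite{GHC} and \cite[Section 2]{GR}. The motivic iterated integrals are
$$I(x_0;x_1,\dots,x_m;x_{m+1})=\Cor(x_1,\dots,x_{m+1})-\Cor(x_0,\dots,x_m).$$
A \emph{word} is a non-empty sequence $w=(a_1,n_1)\dots(a_d,n_d)$ with $a_i\in E^\times$ and $n_i\geq1$. Put $|w|=\sum n_i$. For $k\geq0$, writing $0^k$ for a string of $k$ zeros, define
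$$\Li_k(w)=(-1)^dI(0;0^k,1,0^{n_1-1},a_1,\dots,a_1\cdots a_{d-1},0^{n_d-1};a_1\cdots a_d).$$
This multiple polylogarithm has weight $k+|w|$. Denote by $*$ the quasi-shuffle product of words, in which letters merge by the rule $(a,n)(a',n')=(aa',n+n')$. The following identities are known (see \cite{GGal,GPer,CMRR}).
\begin{itemize}
\item[(C1)] Correlators are invariant under cyclic permutations and translations. For $x_0\neq x_1$, $\Cor(x_0,x_1)$ is the class of $x_1-x_0$. In weight $\geq2$ they are invariant under dilations, and $\Cor(0,\dots,0,x)=0$.
\item[(C2)] Summing over the pairs $i<j$ for which both factors have positive weight,
$$\delta I(x_0;\dots;x_{m+1})=\sum I(x_0;\dots,x_i,x_j,\dots;x_{m+1})\wedge I(x_i;\dots;x_j).$$
\item[(C3)] If $k+|w|\geq2$ and all $r$-th roots of the $a_i$ lie in the field, then
$$\Li_k(w)=r^{k+|w|-d}\sum_{b_i^r=a_i}\Li_k\bigl((b_1,n_1)\dots(b_d,n_d)\bigr).$$
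\item[(C4)] $\Li_k(w*w')=0$ for $k\geq1$.
\end{itemize}
Let us explain why (C4) has no regularization term. By the regularized double shuffle relations \cite{GPer}, $\Li_0(w*w')=0$ unless all the letters are $(1,1)$. By the shuffle relations, $\Li_k(w)=\Li_0(D^kw)/k!$, where $D$ acts on words by the Leibniz rule and $D(a,n)=-n\,(a,n+1)$. Finally, $D$ is a derivation of $*$.

We need these elements over arbitrary rings. Call a variety over a number field $E$ \emph{elementary} if it is the complement of finitely many hyperplanes in an affine space, or of finitely many translates of proper algebraic subgroups in a split torus.

\begin{lemma}\label{lem:points}
Let $Y$ be elementary and $\mathcal C\subset\LL(Y)$ finite-dimensional. Then evaluation at some point $y\in Y(E)$ is injective on $\mathcal C$.
\end{lemma}

\begin{proof}
By Borel's theorem, localization and induction on the strata of the boundary, $H^i(N(Y)_m)=0$ for $i\leq0<m$, and $H^1(N(Y)_m)=H^1(N(E)_m)$ for $m\geq2$. So an element of $\LL_m(Y)$, $m\geq2$, with zero cobracket comes from $E$.

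We can assume that $\mathcal C$ is a graded subcoalgebra. By N\'eron's specialization theorem, there is a point $y$ at which evaluation is injective on $\mathcal C_1\subset\OO(Y)^\times\otimes\Q$. An element of the kernel of lowest weight has zero cobracket. So it comes from $E$ and vanishes.
\end{proof}

\begin{proposition}\label{prop:cor}
For a ring $R$ and elements $x_0,\dots,x_m\in R$ whose differences are zero or invertible, there are elements $\Cor(x_0,\dots,x_m)\in\LL_m(R)$, natural in $R$ and equal to Goncharov's correlators for number fields. They satisfy (C1) and (C2). Over any field they satisfy (C3) and (C4).
\end{proposition}

\begin{proof}
In weight one use (C1), with $\Cor(x,x)=0$. Let $m\geq2$. It is enough to define the correlators on the configuration space $Y$ of $r$ distinct points of $\mathbb A^1_\Q$. It is a tower of split lines, so $L^j(Y)=0$ for $j\neq0$ by \eqref{eq:les} and \eqref{eq:fibre}. For the universal split line $C\to Y$ we get an exact sequence
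$$0\to\LL(Y)\to\LL(C)\to\coLie(\Q^r)\to0.$$
It defines an outer action of $\LL(Y)^\vee$ on the free Lie algebra with $r$ generators, compatible with evaluation at points.

In weight $\geq2$ special derivations embed into outer derivations. So the linear form on special derivations which defines a correlator extends to outer derivations. This gives an element of $\LL_m(Y)$ whose value at each closed point is Goncharov's correlator. By Lemma \ref{lem:points} such an element is unique.

Once we fix which arguments coincide, each of the identities (C1)--(C4) is pulled back from an elementary variety. There it holds by Lemma \ref{lem:points}.
\end{proof}

We define $\PP(R)$ as the span of the correlators.

\begin{lemma}\label{lem:line}
Let $C=\mathbb A^1_R\setminus S$ be a split line. Then $L^j(R)\cong L^j(C)$ for $j>0$. The cokernel of $\LL(R)\to\LL(C)$ is $\coLie(\Q^S)$, and it is spanned by the elements $\Cor(t,u_1,\dots,u_m)$ with $u_i\in S$.
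\end{lemma}

\begin{proof}
Modulo $\LL(R)$, this correlator equals $I(u_0;u_1,\dots,u_m;t)$ for any $u_0\in S$. The terms of (C2) in which both factors involve $t$ give deconcatenation. By induction on $m$, the image of the correlator in $\coLie(\Q^S)$ is $\pm[u_1|\dots|u_m]$. Hence $\LL(C)\to\coLie(\Q^S)$ is surjective, and we conclude by \eqref{eq:les} and \eqref{eq:fibre}.
\end{proof}

\subsection{The rank filtration}\label{sec:rank}

Fix $m\geq2$. For a ring $R$, let $\Psi(R)$ be the quotient of $Q(N(R))_m$ obtained by killing the cohomology in degrees $\leq0$ and the subspace $\PP_m(R)$ in degree one. Thus
$$H^1\Psi(R)=\LL_m(R)/\PP_m(R),\qquad H^{j+1}\Psi(R)=L^j_m(R)\quad(j>0).$$
For a field $F$, let $\Lambda\to N(F)$ be the free algebra on $N(F)_1=(F^\times\otimes\Q)[-1]$, and put $\ol N(F)=N(F)\otimes_\Lambda\Q$. Since $Q(\ol N(F))_m=Q(N(F))_m$, there is a natural map $\ol N(F)_m\to\Psi(F)$. This section is devoted to the following statement.

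\begin{proposition}\label{prop:rank}
For any field $F$ the map $\ol N(F)_m\to\Psi(F)$ is zero on cohomology.
\end{proposition}

A \emph{graded monoid} is an $E_\infty$-space $\MM=\coprod_{r\geq0}\MM_r$ with $\MM_0=*$. Let $K(\MM)$ be the rationalized spectrum of the $\Gamma$-space $J_+\mapsto\MM^J$. The tuples of total rank $\leq r$ define an exhaustive filtration $\Fil_rK(\MM)$. If $\MM$ is a groupoid, then
\begin{equation}\label{eq:gr}
\gr_rK(\MM)=\colim_{V\in\MM_r}D(V),
\end{equation}
where $D(V)$ is the rationalized spectrum of the $\Gamma$-space of decompositions $V=\bigoplus_{j\in J}V_j$, with a disjoint base point. For an algebra $A$ put $\wh A=\prod_iA_i[2i]$. We use three known results.
\begin{itemize}
\item[(K1)] The homology of $\gr_rK(\MM)$ is the $E_\infty$-homology of $\MM$ in rank $r$ \cite{GKRW1}. For the groupoid of vector spaces over an infinite field and $r\geq2$, it vanishes in degrees $\leq2r-2$ (\cite{GKRW2}; see also \cite[Section 1.2]{KRS1}).
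\item[(K2)] The Chern character is a natural morphism of $E_\infty$-rings from $K$-theory to $\wh N$. For a field it is a rational equivalence \cite[Sections 14.2, 16.1]{CD}.
\item[(K3)] $\LL(\Q)=\PP(\Q)$ \cite[Theorem A]{KRS2}.
\end{itemize}

\begin{proof}[The proof of Proposition \ref{prop:rank}]
\emph{Step 1: small ranks.} Let $T(R)\to N(R)$ be the part of the minimal model of $N(R)$ over $N(\Q)$ generated in weights $<m$. It is functorial in $R$, being the value of the left adjoint to truncation of $N(\Q)$-algebras in weights $<m$. The map is an equivalence in weights $<m$, and $Q(T(R))_m=\LL_m(\Q)[-1]$. By (K3), the map $Q(T(R))_m\to\Psi(R)$ has a null-homotopy, which is unique for degree reasons.

Let $\Vect$ be the stack of vector bundles. Let $\Vect'$ be the stack of pairs $(\mathcal E,h)$, where $h\colon\mathcal E\to\OO$ is surjective or $\mathcal E=0$. Both are graded monoids under direct sum, and there is a forgetful map $\Vect'\to\Vect$. The $N(\Q)$-algebra $N(\Vect_r)$ is free on the Chern classes $c_1,\dots,c_r$. By homotopy invariance, $N(\Vect'_r)$ is free on $c_1,\dots,c_{r-1}$.

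Let $\MM$ be one of these two stacks. For an $N(\Q)$-algebra $A$ put
$$X(A)=\coprod_r\Map_{N(\Q)}(N(\MM_r),A).$$
By the K\"unneth formula this is a graded monoid, and there is a natural map $\MM(R)\to X(N(R))$. For $\MM=\Vect$, tensor product with line bundles gives an action of $X(A)_1$ on $X(A)$. The Chern character, together with its additivity and its compatibility with this action, is a compatible system of points of the spaces $\Omega^\infty\wh N(Y)$, where $Y$ runs over products of the stacks $\MM_r$. By Yoneda's lemma it extends to a natural map $K(X(A))\to\wh A$, which is equivariant for $\MM=\Vect$.

Put $r_0=m-1$ for $\Vect$ and $r_0=m$ for $\Vect'$. In ranks $\leq r_0$ the algebras $N(\MM_r)$ are free on classes of weight $<m$. So $X(T(R))\to X(N(R))$ is an equivalence in these ranks, and the Chern character lifts to a map
\begin{equation}\label{eq:T}
\Fil_{r_0}K(\MM(R))\to\wh T(R).
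\end{equation}
Therefore the composition $K(\MM(R))\to\wh N(R)\to\Psi(R)[2m]$ has a null-homotopy on $\Fil_{r_0}$, natural in $R$ and compatible with the forgetful map. For $\Vect$ we obtain a natural map
$$\beta_R\colon K(\Vect(R))/\Fil_{m-1}\to\Psi(R)[2m].$$
The case of $\Vect'$ shows that its restriction to $\gr_mK(\Vect'(R))$ is null, naturally in $R$.

\emph{Step 2: $\beta_F$ is null on $\gr_m$.} For an $m$-dimensional $F$-vector space $V$, let $R_V$ be the localization of $\Sym V$ at all non-zero vectors. It is a filtered colimit of rings of functions on towers of split lines over $F$. By Lemma \ref{lem:line}, the map $\Psi(F)\to\Psi(R_V)$ is bijective on $H^i$ for $i\geq2$ and surjective on $H^1$. Evaluation at rational points shows that it is injective on $H^1$. So it is an equivalence, natural in $V$.

The tautological map $h\colon V\otimes R_V\to R_V$ is surjective on $W\otimes R_V$ for every non-zero subspace $W\subset V$. So every decomposition of $V$ gives a decomposition of $(V\otimes R_V,h)$ in $\Vect'(R_V)$. Hence the composition
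$$D(V)\to\gr_mK(\Vect(F))\xrightarrow{\beta_F}\Psi(F)[2m]\simeq\Psi(R_V)[2m]$$
factors through $\gr_mK(\Vect'(R_V))$, naturally in $V$. By Step 1 it is null, naturally in $V$. It remains to apply \eqref{eq:gr}.

\emph{Step 3: passing to orbits.} Write $K=K(\Vect(F))$. The group $BF^\times$ acts on $K$ by tensor product and preserves the filtration. Denote homotopy orbits by the index $h$. The algebra of chains on $BF^\times$ is free commutative on $(F^\times\otimes\Q)[1]$, and the Chern character identifies it with $\wh\Lambda$. For the algebras involved here the degree of cohomology is at most the weight, so the products defining $\wh A$ are direct sums.

By (K2), we get $K_h\simeq\bigoplus_i\ol N(F)_i[2i]$. By \eqref{eq:T}, the map $(\Fil_{m-1}K)_h\to\ol N(F)_m[2m]$ factors through $(T(F)\otimes_\Lambda\Q)_m[2m]$. So the map $K_h\to\Psi(F)[2m]$ factors through a map
$$(K/\Fil_{m-1})_h\to\Psi(F)[2m]$$
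extending $\beta_F$. The target has homology only in degrees $\leq2m-1$. By (K1), the source has none in degrees $<2m-1$, and its $H_{2m-1}$ is a quotient of $H_{2m-1}(\gr_mK)$. So this map is zero on homology by Step 2.
\end{proof}

\subsection{Lemma about rational points}

\begin{lemma}\label{lem:rational}
There is a number $q(n)$ with the following property. Let $\kappa$ be PAC, or finite with $|\kappa|\geq q(n)$, and let $r\leq n$.
\begin{enumerate}
\item For any $c_{ij}\in\kappa^\times$, $0\leq i<j\leq r$, there are $y_0,\dots,y_r\in\kappa$ with $y_j-y_i\in c_{ij}(\kappa^\times)^M$.
\item Let $\kappa(\theta)$ be an extension of degree $d\leq M$, and let $\xi_0,\dots,\xi_r\in\kappa(\theta)$ be distinct. Put $e=d+3$. There are $u_i\in\kappa[t]$ of degree $\leq e$ with $u_i(\theta)=\xi_i$, such that each $u_j-u_i$, $i<j$, has $e$ distinct roots in $\kappa$.
\end{enumerate}
\end{lemma}

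For one polynomial, the monodromy computation below is of the kind used in \cite{BS,BBR}.

\begin{proof}
In each case we need a rational point on a smooth variety whose complexity is bounded in terms of $n$, since $M\leq15^{n^2}$. By the PAC property or the Lang--Weil estimates, it is enough to show that this variety is geometrically irreducible. So we work over $\ol\kappa$.

(i) The variety is given by $y_j-y_i=c_{ij}z_{ij}^M$, $z_{ij}\neq0$. It is irreducible by Kummer theory, because the $y_j-y_i$ define distinct prime divisors.

(ii) Let $P$ be the minimal polynomial of $\theta$, and let $\rho_i$ be the polynomial of degree $<d$ with $\rho_i(\theta)=\xi_i$. Put $u_i=\rho_i+Pq_i$, where $q_i$ runs over the space $W$ of polynomials of degree $\leq3$. Our variety parametrizes the tuples $(q_i)$ together with an ordering of the $e$ distinct roots of each $u_j-u_i$. We have to show that the monodromy group $G$ over $W^{r+1}$ is the whole of $\prod_{i<j}S_e$.

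Fix $i<j$ and consider $g_q=\rho_j-\rho_i+Pq$ for $q\in W$. Its roots are not roots of $P$. Prescribing roots of total multiplicity $\mu\leq4$ imposes $\mu$ independent affine conditions on $q$. This has three consequences. First, the variety $Z$ of pairs $(q,\alpha)$ with $g_q(\alpha)=0$ is smooth. Second, the generic $g_q$ is separable and its monodromy is $2$-transitive. Third, the pairs $(q,\alpha)$ with $\alpha$ a multiple root form a threefold, in which a triple root, a second multiple root, or $\deg q<3$ occur only in dimension $\leq2$. So some $g_{q^*}$ has degree $e$, one double root and $e-2$ simple roots.

Choose a point of $W^{r+1}$ at which $q_j-q_i=q^*$ and all the other differences have $e$ distinct roots. This is possible, since each of the other $q_l-q_k$ remains arbitrary. Over the strict henselization at this point the other differences split. Since $Z$ is smooth, $u_j-u_i$ is a product of linear factors and one irreducible quadratic factor. Hence $G$ contains a transposition lying in the factor $(i,j)$. By $2$-transitivity its conjugates generate this factor.
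\end{proof}

\section{Multiple polylogarithms over admissible fields}

In this section $n\geq2$ is fixed and $F$ is admissible with $|\kappa|\geq q(n)$. In the henselian case we denote by $v$, $\OO$ and $\pi$ the valuation, its ring and a uniformiser. By Hensel's lemma the elements of $1+\pi\OO$ are $M$-th powers. For a tuple $x=(x_0,\dots,x_m)$ we put $x_{ij}=x_j-x_i$.

\subsection{Correlators of powers}\label{sec:powers}

Let $\II_m\subset\PP_m(F)$ be the span of the elements $\Cor(0,u_1,\dots,u_m)$ such that all the $u_i$ are $M_1$-th powers, or all of them are $M_2$-th powers. We allow $u_i=0$.

\begin{proposition}\label{prop:span}
For $2\leq m\leq n$ we have $\II_m=\PP_m(F)$.
\end{proposition}

We need a lemma, which is a weak form of the decomposition relation of \cite{KRS1}.

\begin{lemma}\label{lem:kummer}
Let $m\geq2$, $x,y\in F^{m+1}$ and $s\in\{1,2\}$. Assume that for all $i,j$ either $x_{ij}=y_{ij}=0$, or both are non-zero and $x_{ij}/y_{ij}$ is an $M_s$-th power. Then $\Cor(x)\equiv\Cor(y)$ modulo $\II_m$.
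\end{lemma}

\begin{proof}
Let $S\subset F^\times$ be the set of these ratios. There is $c\in F^\times$ such that $1-u/c$ is a non-zero $M_s$-th power for every $u\in S$. In the henselian case take $v(c)\ll0$. In the PAC case take a point on the geometrically integral curve given by $1-u/c=z_u^{M_s}\neq0$, $u\in S$.

By Lemma \ref{lem:line}, the element $\Cor(x-ty)\in\LL_m(\mathbb A^1_F\setminus S)$ is a constant plus a combination of the $\Cor(t,u_1,\dots,u_m)$, $u_i\in S$. At $t=0$ these lie in $\II_m$. At $t=c$ they equal $\Cor(0,1-u_1/c,\dots,1-u_m/c)$ by (C1), so they also lie in $\II_m$. Hence $\Cor(x)\equiv\Cor(x-cy)$.

The same argument applies to $\Cor(y-tx)$ at $t=0$ and $t=1/c$, because $u^{-1}-c^{-1}=u^{-1}(1-u/c)$. It gives $\Cor(y)\equiv\Cor(y-x/c)=\Cor(x-cy)$.
\end{proof}

\begin{proof}[The proof of Proposition \ref{prop:span}]
Let $x\in F^{m+1}$. All modifications below are applied to the set of distinct entries of $x$. Choose $b>0$ with $b\equiv0\bmod M_1$ and $b\equiv1\bmod M_2$.

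Assume first that $F$ is PAC. By Lemma \ref{lem:rational}(i) there is $y$ with $y_{ij}\in x_{ij}^{1-b}(F^\times)^M$ for $i<j$. Then $y_{ij}/x_{ij}$ is an $M_1$-th power and $y_{0j}$ is an $M_2$-th power. By Lemma \ref{lem:kummer},
$$\Cor(x)\equiv\Cor(y)=\Cor(0,y_{01},\dots,y_{0m})\equiv0.$$

Now let $F$ be henselian. We can assume that $x_i\in\OO$. Take $A$ larger than all finite $v(x_{ij})$. Write $x_i\equiv\sum_{a<A}s_{a,i}\pi^a\bmod\pi^A$, with digits from a fixed set of representatives of $\kappa$, and put
$$x_i'=\sum_{a<A}s_{a,i}\pi^{ab}.$$
If $v(x_{ij})=a$, then $x'_{ij}/x_{ij}\in\pi^{a(b-1)}(1+\pi\OO)$ is an $M_2$-th power. So $\Cor(x)\equiv\Cor(x')$.

We have $x'_{ij}=\pi^{ab}\epsilon_{ij}$, where $\epsilon_{ij}$ is a unit and $\pi^{ab}$ is an $M_1$-th power. By Lemma \ref{lem:rational}(i) and Hensel's lemma there is $y$ with $y_{ij}\in\epsilon_{ij}^{1-b}(\OO^\times)^M$. As in the first case, $\Cor(x')\equiv\Cor(y)\equiv0$.
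\end{proof}

\subsection{Cofreeness}\label{sec:free}

\begin{proposition}\label{prop:free}
If $\mu_M\subset F$, then $\PP(F)/\PP_1(F)$ is cofree up to weight $n$.
\end{proposition}

Let $\g=\bigoplus_{m\geq2}\PP_m(F)^\vee$ be the dual Lie algebra. Its elements need not be homogeneous. We extend them by zero to $\PP_1(F)$. For $\sigma\in\g$ and a word $w$ define the finite sum
$$J\sigma(w)=\sum_{k\geq0}\sigma(\Li_k(w)).$$
Let $\g^c$ be the space of those $\sigma$ for which $J\sigma(w)=0$ when $|w|<c$, and $\sigma(\PP_m(F))=0$ when $m\leq c$. Then $\g^1=\g$. For $\sigma\in\g^c$, let $J_c\sigma$ be the restriction of $J\sigma$ to the words with $|w|=c$.

Let $\f=\bigoplus_c\f_c$ be the Lie algebra dual to the indecomposables of the quasi-shuffle Hopf algebra, graded by $|w|$. It is free, because this Hopf algebra is isomorphic to the shuffle Hopf algebra \cite{Hof}. The term $k=0$ does not contribute to $J_c\sigma$. So $J_c\sigma\in\f_c$ by (C4).

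\begin{lemma}\label{lem:J}
\begin{enumerate}
\item For $\sigma\in\g^c$ and $\tau\in\g^{c'}$ we have $[\sigma,\tau]\in\g^{c+c'}$ and $J_{c+c'}[\sigma,\tau]=[J_c\sigma,J_{c'}\tau]$.
\item Let $\mu_M\subset F$ and $c<n$. If $\sigma\in\g^c$ has only components of weight $\leq n^2$ and $J_c\sigma=0$, then $\sigma\in\g^{c+1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Modulo terms with a factor of weight one, (C2) gives
\begin{equation}\label{eq:delta}
\delta\Li_k(w)=\sum_{\substack{w=w'w''\\k=k'+k''}}\Li_{k''}(w'')\wedge\Li_{k'}(w')+\sum_\alpha\Li_k(w_\alpha)\wedge\xi_\alpha,
\end{equation}
where the words $w_\alpha$ and the elements $\xi_\alpha\in\PP_{|w|-|w_\alpha|}(F)$ do not depend on $k$. Indeed, the second sum consists of the pairs $i<j$ for which $x_i$ is not among the initial zeros. If $x_i$ is an initial zero, the term vanishes by (C1) unless $x_j$ is a non-zero argument other than the first and the last. After rescaling, these terms form the first sum.

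Sum \eqref{eq:delta} over $k$ and pair it with $\sigma\wedge\tau$, for $|w|\leq c+c'$. A product $J\sigma(w_\alpha)\tau(\xi_\alpha)$ can be non-zero only if $|w_\alpha|\geq c$ and $|w|-|w_\alpha|>c'$, which is impossible. The same holds with $\sigma$ and $\tau$ exchanged. So only the first sum contributes. It is the deconcatenation cobracket, which defines the bracket of $\f$. The condition on the weights of $[\sigma,\tau]$ is clear.

(ii) The function $J\sigma$ vanishes on all words with $|w|\leq c$. Let $w$ be such a word in which all the $a_i$ are $M_s$-th powers. Applying (C3) with $r=\ell_s^{\,j}$, we get
$$\sum_{0\leq k<n^2}\ell_s^{-jk}\,\sigma(\Li_k(w))=0,\qquad 0\leq j<n^2.$$
This is a Vandermonde system, so $\sigma(\Li_k(w))=0$ for each $k$.

Put $m=c+1$, and let $u_1,\dots,u_m$ be $M_s$-th powers. The difference
$$\Cor(0,u_1,\dots,u_m)-\Cor(0,0,u_1,\dots,u_{m-1})=I(0;0,u_1,\dots,u_{m-1};u_m)$$
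is either zero or equal to $\pm\Li_k(w)$, with $k\geq1$ and $w$ as above. Iterating, we get $\sigma(\Cor(0,u_1,\dots,u_m))=0$. By Proposition \ref{prop:span}, $\sigma$ vanishes on $\PP_{c+1}(F)$.
\end{proof}

\begin{proof}[The proof of Proposition \ref{prop:free}]
Let $U_1$ be a graded complement to $[\g,\g]$ in weights $\leq n$, and let $\mathfrak l=\Lie(U_1)$ be the free Lie algebra on it. The map $\gamma\colon\mathfrak l\to\g$ is surjective in weights $\leq n$. We have to show that it is injective.

For $c=1,\dots,n$ we construct subspaces $V_1,\dots,V_{c-1},U_c\subset\mathfrak l$, not necessarily homogeneous in weight, with the following properties.
\begin{itemize}
\item[(a)] Their sum is direct and generates $\mathfrak l$ freely.
\item[(b)] $\gamma V_b\subset\g^b$ and $\gamma U_c\subset\g^c$. The weights occurring in $V_b$ are at most $bn$, and those in $U_c$ are at most $cn$.
\item[(c)] Give $V_b$ degree $b$. The graded homomorphism $\phi\colon\Lie(V_1\oplus\dots\oplus V_{c-1})\to\f$, equal to $J_b\gamma$ on $V_b$, is injective.
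\end{itemize}
For $c=1$ there is nothing to do. Assume that these spaces are constructed for some $c<n$. By Lemma \ref{lem:J}(i), an element $z\in\Lie(V_1\oplus\dots\oplus V_{c-1})$ of degree $e$ satisfies
\begin{equation}\label{eq:lead}
\gamma z\in\g^e,\qquad J_e\gamma z=\phi z,
\end{equation}
and its weights are at most $en$.

Let $U'\subset U_c$ consist of the elements $u$ such that $J_c\gamma u=\phi z(u)$ for some $z(u)$ of degree $c$. By (c), $z(u)$ is unique. Let $V_c$ be a complement to $U'$ in $U_c$, and put $U_{c+1}=\{u-z(u)\mid u\in U'\}$. This is a triangular change of generators, so (a) is preserved. Property (b) follows from \eqref{eq:lead} and Lemma \ref{lem:J}(ii). The spaces $V_1,\dots,V_c$ map isomorphically onto a minimal space of generators of a graded subalgebra of $\f$. So (c) follows from the Shirshov--Witt theorem.

The space $\gamma U_n\subset\g^n$ has no components of weight $\leq n$. So $U_n$ maps to zero in $\mathfrak l/[\mathfrak l,\mathfrak l]=U_1$, and $U_n=0$ by (a). Thus $\mathfrak l=\Lie(V_1\oplus\dots\oplus V_{n-1})$. If $z\in\mathfrak l$ is non-zero and $z_e$ is its component of lowest degree, then $J_e\gamma z=\phi z_e\neq0$ by \eqref{eq:lead} and (c). Hence $\gamma z\neq0$.
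\end{proof}

\subsection{Lifts with rational singularities}\label{sec:lift}

Let $\theta$ be a primitive $M$-th root of unity, $F'=F(\theta)$ and $d=[F':F]$. The field $F'$ is admissible. In the henselian case it is unramified over $F$, with ring of integers $\OO[\theta]$.

\begin{proposition}\label{prop:lift}
For any distinct $x_0,\dots,x_r\in F'$, $r\leq n$, there are $f_0,\dots,f_r\in F[t]$ such that $f_i(\theta)=x_i$ and each $f_j-f_i$, $i<j$, is a product of linear factors over $F$.
\end{proposition}

\begin{proof}
For a PAC field this is Lemma \ref{lem:rational}(ii). Let $F$ be henselian. We can assume that $x_i\in\OO[\theta]$. Put $e=d+3$. By induction on $a\geq0$, we attach to each residue class $B$ modulo $\pi^a$ containing some $x_i$ a polynomial $f_B\in\OO[t]$ of degree $\leq e$ with $f_B(\theta)\in B$.

For $a=0$ put $f_B=0$. Given $f_B$, the classes $B'\subset B$ modulo $\pi^{a+1}$ containing some $x_i$ correspond to the distinct residues $\xi_{B'}$ of the elements $\pi^{-a}(x_i-f_B(\theta))$. Apply Lemma \ref{lem:rational}(ii) to these residues. Lift the resulting polynomials to $u_{B'}\in\OO[t]$ of degree $\leq e$, and put $f_{B'}=f_B+\pi^au_{B'}$.

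Stop at a level $A$ larger than all $v(x_{ij})$. For the class $B\ni x_i$ of this level put $f_i=f_B+\pi^Ah_i$, where $h_i\in\OO[t]$ has degree $<d$ and is chosen so that $f_i(\theta)=x_i$. If $v(x_{ij})=a$, then $\pi^{-a}(f_j-f_i)$ is an integral polynomial of degree $\leq e$ whose reduction has $e$ distinct roots in $\kappa$. It splits by Hensel's lemma.
\end{proof}

\section{The proofs of the main results}\label{sec:proofs}

In weight one there is nothing to prove, so we assume that $n\geq2$.

\subsection{The proof of Theorem \ref{th:roots}}\label{sec:proofroots}

We show by induction on $m\leq n$ that $\LL_m(F)=\PP_m(F)$ and $L^j_m(F)=0$ for $j>0$. For $m\geq2$ this means that the complex $\Psi(F)$ of Section \ref{sec:rank} is acyclic.

Consider the minimal model of $\ol N(F)$. Let $A$ be its subalgebra generated by all generators of weight $<m$, the generators of weight $m$ and degree $\leq0$, and $\PP_m(F)$. Then $\ol N(F)_m/A_m\simeq\Psi(F)$. By the inductive assumption $A$ is $K(\pi,1)$, and $\LL(A)=\PP(F)/\PP_1(F)$ in weights $\leq m$. Proposition \ref{prop:free} and Lemma \ref{lem:degree} give $H^{i+1}(A_m)=0$ for $i\geq1$.

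Hence the map $H^i(\ol N(F)_m)\to H^i\Psi(F)$ is surjective for $i\geq1$. It is zero by Proposition \ref{prop:rank}. So $\Psi(F)$ is acyclic. The statement about cofreeness now follows from Proposition \ref{prop:free}. Note that we have also proved Theorem \ref{th:main} in the case $\mu_M\subset F$. \qed

\subsection{The proof of Theorem \ref{th:main}}

Let $F'=F(\theta)$ be as in Section \ref{sec:lift}. By Section \ref{sec:proofroots}, $F'$ is $K(\pi,1)$ up to weight $n$ and $\LL_m(F')=\PP_m(F')$ for $m\leq n$. We can assume that $\theta\notin F$.

\begin{lemma}\label{lem:quotient}
The cokernel $\mathcal C$ of $\LL(F)\to\LL(F')$ is cofree up to weight $n$.
\end{lemma}

\begin{proof}
Let $R$ be the localization of $F[t]$ at all the elements $t-a$, $a\in F$. By Lemma \ref{lem:line}, the cokernel of $\LL(F)\to\LL(R)$ is a cofree Lie coalgebra. Evaluation at $\theta$ maps it to $\mathcal C$. By Proposition \ref{prop:lift}, every correlator of weight $\leq n$ over $F'$ is the value at $\theta$ of a correlator over $R$. So the map is surjective in weights $\leq n$. Its image is cofree by the Shirshov--Witt theorem.
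\end{proof}

Let $m\leq n$, and assume by induction that $F$ is $K(\pi,1)$ up to weight $m-1$. Let $A$ be the subalgebra of the minimal model of $N(F)$ generated by the generators of weight $<m$ and those of weight $m$ and degree $\leq1$. Then $L^j(A)=0$ for $j>0$, and $\LL(A)=\LL(F)$ in weights $\leq m$. Put
$$B=N(F)\otimes_A\Q,\qquad B'=N(F')\otimes_A\Q.$$
By construction $H^{j+1}(B_m)=L^j_m(F)$ for $j>0$.

By \eqref{eq:les}, the algebra $B'$ is $K(\pi,1)$ up to weight $m$, and $\LL(B')=\mathcal C$ in weights $\leq m$. So Lemmas \ref{lem:quotient} and \ref{lem:degree} give $H^{j+1}(B'_m)=0$ for $j>0$. The transfer divided by $[F':F]$ is an $N(F)$-linear retraction of $N(F)\to N(F')$. Hence $B_m$ is a direct summand of $B'_m$, and $L^j_m(F)=0$ for $j>0$. \qed

\subsection{The proofs of Corollaries \ref{cor:local} and \ref{cor:K}}

Item (i) of Corollary \ref{cor:local} and the statement about PAC fields are particular cases of the two theorems. An algebraic extension of $\Q_p$ with infinite residue field is a filtered union of finite extensions with $|\kappa|\geq q(n)$, and the functors $L^j$ commute with filtered colimits. This proves item (ii).

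Under the assumptions of Corollary \ref{cor:K}, the minimal model of $N(F)$ has no generators of degree $\leq0$ in weights $\leq n$. By Theorem \ref{th:main} it has none of degree $\geq2$. So in these weights it is the complex $\Lambda^\bullet\LL(F)$. \qed

\end{document}
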